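# Alternating quotients of Coxeter groups and hypertopes with prescribed correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a connected Coxeter diagram with finite labels whose group is infinite and word-hyperbolic, and let $H$ be any group of symmetries of $M$. We show that every large enough alternating or symmetric group is the automorphism group of a regular hypertope with diagram $M$ whose correlations induce exactly $H$ on the types. Geometries with trialities but no dualities are the case $H=C_3$. The proof extends Higman's conjecture on alternating quotients from Fuchsian groups to cubulated hyperbolic groups, which answers a question of Caprace. We also extend it to all Coxeter groups that are not virtually abelian.

## 1. Introduction

A *hypertope* is a thin, residually connected incidence geometry $\Gamma$. Its correlations form a group $\operatorname{Cor}\Gamma$, and those that preserve every type form $\operatorname{Aut}\Gamma$. It is *regular* if $\operatorname{Aut}\Gamma$ is flag-transitive. It is *chiral* if $\operatorname{Aut}\Gamma$ has two orbits on chambers and adjacent chambers lie in different orbits. It has diagram $M=(m_{ij})$ if its residues of type $\{i,j\}$ are $m_{ij}$-gons.

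The correlations of $\Gamma$ induce a subgroup $H\le\operatorname{Aut}M$. We ask which pairs $(M,H)$ occur, and whether they occur with a simple automorphism group.

### Previous results

- Leemans, Stokes and Tranchida [LStT] found the first infinite family of flag-transitive geometries with trialities but no dualities. The groups are Suzuki groups and the diagram is the triangle $(m,m,m)$. They could prove flag-transitivity only for $m=5$.
- Delaby, Leemans and Tranchida [DLT] gave thick examples. Delaby [De] gave two infinite families of rank three with alternating or symmetric groups.
- Leemans, Spiga and Tranchida [LSpT] used 2-groups to realize the full group $H=\operatorname{Aut}M$ when $M$ is a connected graph with all edges labelled 4. Hence every abstract finite group occurs as some $H$.

On the group-theoretic side, Everitt [Ev] proved Higman's conjecture that every finitely generated non-elementary Fuchsian group maps onto all but finitely many $A_n$; see also [LS]. Buran [Bu] obtained alternating quotients of right-angled Coxeter groups. Long and Reid [LR] showed that hyperbolic 3-manifold groups are residually simple. Caprace [Ca, §5] asked whether non-elementary virtually special hyperbolic groups with no non-trivial finite normal subgroup are fully residually alternating.

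### New results

**Theorem A.** *Let $M$ be a connected Coxeter diagram with finite labels whose Coxeter group is infinite and word-hyperbolic. Let $H\le \operatorname{Aut}M$ be any subgroup. For all sufficiently large $n$, and for both $F=A_n$ and $F=S_n$, there is a finite regular hypertope $\Gamma$ with diagram $M$ such that*
$$\operatorname{Aut}\Gamma\cong F,\qquad \operatorname{Cor}\Gamma\cong F\times H,$$
*and the correlations induce exactly $H$ on the types. For $F=A_n$ there is also a chiral hypertope with these properties.*

By Moussong's criterion [Da], an infinite Coxeter group is word-hyperbolic exactly when its diagram has no connected affine subdiagram of rank at least 3 and no two disjoint, non-adjacent, non-spherical subdiagrams. Complete diagrams with labels at least 4 qualify.

**Corollary.** *Let $r\ge3$, $m\ge4$ and $H\le S_r$. For all large $n$ there is a regular hypertope of rank $r$, with all labels $m$ and automorphism group $A_n$, whose correlations induce exactly $H$. In particular, trialities without dualities occur for every diagram $(m,m,m)$ with $m\geq4$.*

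Let $\mathcal S$ be the class of non-elementary hyperbolic groups that act properly and cocompactly on a CAT(0) cube complex and have no non-trivial finite normal subgroup. For hyperbolic groups, having such an action is equivalent to being virtually compact special [Ag, Wi].

Let $G$ have finite index in a group $E$. Fix a homomorphism $\varepsilon:G\to\{\pm1\}$, a finite set $B\subset G\setminus\{1\}$, and a finite-index normal subgroup $E_0$ of $E$ contained in $G$. Call $\rho:G\to S_n$ *suitable* if

1. $\rho(G)\ge A_n$ and $\operatorname{sgn}\circ\rho=\varepsilon$;
2. $B\cap\ker\rho=\emptyset$;
3. the normalizer of $E_0\cap\ker\rho$ in $E$ is $G$.

**Theorem B.** *If $E\in\mathcal S$, then for all $G,\varepsilon,B,E_0$ there is a suitable $\rho:G\to S_n$ for every sufficiently large $n$.*

This answers Caprace's question, with every large degree. By [BW], it shows that every closed hyperbolic 3-manifold group maps onto all but finitely many alternating groups.

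**Theorem C.** *Let $G$ have finite index in an irreducible Coxeter group of finite rank that is neither spherical nor affine. Let $B\subset G\setminus\{1\}$ be finite. For every sufficiently large $n$ there is an epimorphism $G\to A_n$ whose kernel misses $B$. Consequently, a Coxeter group of finite rank maps onto all but finitely many alternating groups if and only if it is not virtually abelian.*

Theorem C needs no hyperbolicity, but for non-hyperbolic diagrams we do not prove that its quotients give hypertopes. We give no explicit bounds on $n$.

We cut permutation actions along walls and reglue them. This is a higher-dimensional version of Higman's composition of coset diagrams (see [Ev]), and an analogue of Johnson–Millson bending. Obtaining free quotients from separable walls goes back to Lubotzky [Lu]. Controlling normalizers through such quotients is in the spirit of [BL].

## 2. Regluing permutation actions

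In §§2–4, a finitely generated group $G$ acts on a CAT(0) cube complex $\Sigma$. Fix a hyperplane $\omega$ with half-spaces $\pm\alpha$, and an endpoint $o$ of an edge dual to $\omega$. Put
$$D=\{g\in G: g\omega\cap\omega\neq\emptyset\}=D^{-1}.$$
Fix a finite-index normal subgroup $N$ of $G$ such that every element of $K:=N\cap D$ preserves $\alpha$. Thus $K$ is the stabilizer of $\omega$ in $N$.

**Definition.** A subset $P$ of a finite $G$-set $X$ is a *set of ports* if $K$ fixes $P$ pointwise and $gP\cap P=\emptyset$ for all $g\in D\setminus K$.

Let $\sigma\in\operatorname{Sym}(P)$. For each oriented edge $(u,v)$ of $\Sigma$ we define $t_{uv}\in\operatorname{Sym}(X)$. For $p\in P$, and for every $g$ such that the edge is dual to $g\omega$, set
$$t_{uv}(gp)=\begin{cases}g\,\sigma(p)&\text{if }v\in g\alpha,\\ g\,\sigma^{-1}(p)&\text{if }u\in g\alpha.\end{cases}\tag{1}$$
All other points are fixed.

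Suppose $gp=g'p'$ and $g\omega$ meets $g'\omega$. Then $g^{-1}g'\in K$, so $p=p'$ and $g\alpha=g'\alpha$. Hence (1) is well defined, and edges dual to crossing hyperplanes give permutations with disjoint supports.

The permutation $t_{uv}$ depends only on the oriented hyperplane, and $t_{vu}=t_{uv}^{-1}$. So the product around every square is trivial. Since $\Sigma$ is simply connected, composing along paths defines $t_{uv}$ for all vertices, with
$$t_{uw}=t_{vw}t_{uv},\qquad t_{gu,gv}=g\,t_{uv}\,g^{-1}.$$
It follows that
$$g*x=t_{go,o}(gx)$$
is a new action of $G$ on $X$. We call it the action *reglued by* $\sigma$.

**Lemma 1.**

(a) *If $\sigma$ is even, the old and new actions have the same sign character.*

(b) *$P$ is a set of ports for the new action.*

(c) *Changing $\sigma$ at $k$ points changes the new action of $g$ at no more than $c_gk$ points, where $c_g$ does not depend on $X$.*

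*Proof.* For an edge $(u,v)$, the permutation $t_{uv}$ is a product of at most $|G:N|$ disjoint copies of $\sigma^{\pm1}$. This gives (a) and (c).

For (b), an edge in the carrier of $\omega$ is dual either to $\omega$ or to a hyperplane crossing $\omega$. In the first case its permutation preserves $P$. In the second it fixes $P$ pointwise.

If $g\in K$, then $go$ is joined to $o$ by edges of the second kind, so $g*p=p$ for $p\in P$. If $g\in D\setminus K$, choose a vertex $v$ in the carriers of both $\omega$ and $g\omega$. Then $t_{go,v}$ preserves $gP$ and $t_{vo}$ preserves $P$. Hence $(g*P)\cap P=t_{vo}(gP\cap P)=\emptyset$. ∎

Let $G$ act diagonally on the graph $\Sigma^{(1)}\times X$, using the old action on $X$. In the two cases of (1), label the edge from $(u,gp)$ to $(v,gp)$ by $p$ or $p^{-1}$ respectively. These labels are $G$-invariant. Call $P$ *non-separating* if $G\backslash(\Sigma^{(1)}\times X)$ is connected after the labelled edges are deleted.

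Given weights $w:P\to\mathbb Q$, give the label $p^{\pm1}$ the weight $\pm w(p)$. For $g$ in the stabilizer $G_x$, let $\chi^w_x(g)$ be the total weight of a path from $(go,x)$ to $(o,x)$. This is a homomorphism $G_x\to\mathbb Q$ that does not depend on the base vertex. Therefore
$$\chi^w_{hx}(hgh^{-1})=\chi^w_x(g).\tag{2}$$

## 3. A criterion for alternating quotients

Let $G$ have finite index in $E$. Identify two homomorphisms from finite-index subgroups of $E$ to $\mathbb Q$ if they agree on a finite-index subgroup. They form a vector space, on which $E$ acts by $(d\chi)(g)=\chi(d^{-1}gd)$.

For a set of ports $P\subset G/\Lambda$, write $x_0$ for the trivial coset and put $V_P=\{\chi^w_{x_0}:w\in\mathbb Q^P\}$. The group $\Lambda$ fixes $V_P$ pointwise.

**Proposition 2.** *Assume the following.*

**(H1)** *$G$ has a finite generating set $g_1,\dots,g_k$ disjoint from $DN$.*

**(H2)** *For some finite-index subgroup $\Lambda\le N$, the set $G/\Lambda$ has a non-separating set $P$ of at least three ports, and no $d\in E\setminus\Lambda$ acts on $V_P$ as a scalar.*

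*If $N\le\ker\varepsilon$ and $B\cap N=\emptyset$, then there is a suitable $\rho:G\to S_n$ for every large $n$.*

*Proof.* Shrinking $E_0$ strengthens the conclusion, so assume $E_0\le\Lambda$. Put $X_0=G/\Lambda$ and choose distinct $a,b,c\in P$.

By (H2), the equations $d\chi^w_{x_0}=\pm\chi^w_{x_0}$ with $d\notin\Lambda$ define finitely many proper linear subspaces of $\mathbb Q^P$. Choose an integral $w$ outside them with $w(a)=1$. For $x=d\Lambda\in E/\Lambda$, put $\chi_x=d\chi^w_{x_0}$. By (2), this equals $\chi^w_x$ when $x\in X_0$.

Each $d$ has a power in $\Lambda$, so it can only rescale $\chi_{x_0}$ by $\pm1$. Hence the $\chi_x$ are pairwise linearly independent. For distinct $x,x'\in E/\Lambda$, fix $g_{x,x'}\in E_0$ with
$$\chi_x(g_{x,x'})=0\ne\chi_{x'}(g_{x,x'}).$$

**The construction.** A *piece* is a finite transitive $G$-set with a chosen non-empty set of ports. By (H1), $G/N$ with ports $\{N,g_iN\}$ is a piece for each $i$. Let $Z$ be a finite disjoint union of pieces that includes these $k$ pieces, and let $P_Z$ be its set of ports.

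For large odd $m$, put
$$X=(X_0\times\mathbb Z/m)\sqcup Z,$$
with $G$ acting trivially on $\mathbb Z/m$. Its ports are $(P\times\mathbb Z/m)\sqcup P_Z$. Call the sets $F_x=\{x\}\times\mathbb Z/m$ *fibres*.

Let $\sigma_0$ fix $P_Z$ pointwise and send $(p,y)$ to $(p,y+w(p))$. Let $\sigma_1$ be the product of the following disjoint 3-cycles:

- the cycle $((b,0),(b,1),(b,2))$;
- for each $z\in P_Z$, a cycle through $z$ and two points of $F_c$.

Let $\rho$ be the action reglued by $\sigma=\sigma_0\sigma_1$. Since $m$ is odd, $\sigma$ is even.

Keep $Z$ fixed and let $m\to\infty$. "Almost all" will mean all but a number bounded independently of $m$. We use two facts.

**(F1)** Each fixed $g\in G$ maps almost all of $F_x$ into $F_{gx}$. If $g\in E_0$, then $g*(x,y)=(x,y+\chi_x(g))$ for almost all $y$.

For $\sigma_0$ this holds with no exceptions, so it follows from Lemma 1(c).

**(F2)** The stabilizer of $F_x$ induces at least $\operatorname{Alt}(F_x)$ on it.

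Since $P$ is non-separating, the quotient graph of $X_0$ has a closed path at $(o,x)$ whose only label is one occurrence of $a$. Lift it to a path from $(go,x)$ to $(o,x)$ with $g\in G_x$. Then $g$ acts on $F_x$ as $y\mapsto y+1$. Using $b$ instead gives a translation composed with $(0\,1\,2)$. These two permutations generate $A_m$.

**Step 1. An invariant equivalence relation with a whole fibre in one class has only one class.**

Let $f$ be the quotient map, and write $*$ also for the induced action on classes. For a vertex $v$ of $\Sigma$ and $\xi\in X$, put $\Phi(v,\xi)=f(t_{vo}\xi)$. Then
$$\Phi(u,\xi)=\Phi(v,t_{uv}\xi),\qquad \Phi(gv,g\xi)=g*\Phi(v,\xi).$$

Consider the pairs $(v,x)$ for which $\Phi(v,\cdot)$ is constant on $F_x$. They form a non-empty $G$-invariant set that is closed under moving along unlabelled edges. Since $P$ is non-separating, every pair has this property.

Let $(u,v)$ be an edge dual to $\omega$ with $v\in\alpha$. For $p\in P$, the permutation $\sigma$ maps some point of $F_p$ into $F_p$. So $\Phi(u,F_p)=\Phi(v,F_p)$. For $z\in P_Z$, both $\sigma z$ and $\sigma^{-1}z$ lie in $F_c$, so
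$$\Phi(u,z)=\Phi(v,F_c)=\Phi(u,F_c)=\Phi(v,z).$$

By equivariance, $\Phi(\cdot,\xi)$ does not change along any edge. Hence $\Phi(v,\xi)=f(\xi)$ for all $v$. It follows that $f(g\xi)=g*f(\xi)$, so $f$ is also equivariant for the *old* action on $X$. It also follows that $f$ takes a single value $\gamma$ on $F_c\cup P_Z$.

The piece with ports $\{N,g_iN\}$ gives $g_i*\gamma=\gamma$. Thus $G$ fixes $\gamma$. Every old orbit meets $F_c\cup P_Z$, so $f$ is constant.

**Step 2. $\rho(G)\ge\operatorname{Alt}(X)$.**

By (F2), Step 1 applies to the orbit relation. So $\rho$ is transitive.

Suppose there is a non-trivial block system. By (F2) and Step 1, each block meets each fibre at most once. At most $|Z|$ blocks meet $Z$. So for some $x\ne x_0$, at least $m/(2|X_0|)$ blocks meet both $F_{x_0}$ and $F_x$.

By (F1), $g_{x_0,x}$ fixes almost every point of $F_{x_0}$, and moves almost every point of $F_x$ to another point of $F_x$. One of these blocks therefore contains two points of $F_x$, a contradiction.

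So $\rho(G)$ is primitive. By (F2), its order is at least $m!/2$, which exceeds $4^{|X|}$ for large $m$. A primitive group of degree $n$ not containing $A_n$ has order less than $4^n$ [PS]. This proves Step 2.

**Step 3. Conditions 2 and 3 of suitability hold.**

An element of $B$ lies outside $N$, so it moves $x_0$. By (F1), it is not in $\ker\rho$.

Let $d$ be one of a fixed set of representatives of the non-trivial cosets of $G$ in $E$. Suppose that $d$ normalizes $E_0\cap\ker\rho$. By Step 2, $\rho(E_0)$ is alternating or symmetric for large $m$. The automorphism of $\rho(E_0)$ induced by $d$ is therefore conjugation by some $\pi\in\operatorname{Sym}(X)$.

For some $x\in X_0$, the permutation $\pi$ maps at least $m/(2|X_0|)$ points of $F_{x_0}$ into $F_x$. As $d\notin G$, we have $d^{-1}x\ne x_0$. Put $g=g_{x_0,d^{-1}x}$. Then $g$ fixes almost all of $F_{x_0}$. But $dgd^{-1}$ moves almost all of $F_x$, because
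$$\chi_x(dgd^{-1})=\chi_{d^{-1}x}(g)\ne0.$$
This contradicts $\pi\rho(g)\pi^{-1}=\rho(dgd^{-1})$.

**Step 4. Every large degree occurs, with sign $\varepsilon$.**

Put $\mu=2|X_0|$. The *type* of a finite $G$-set is the pair (size, sign character) in the finite group
$$\mathbb Z/\mu\times\operatorname{Hom}(G,\{\pm1\}).$$
The types of disjoint unions of pieces form a submonoid, hence a subgroup $\mathcal A$. We claim that $\mathcal A\supseteq\mathbb Z/\mu\times\{1,\varepsilon\}$.

Choose $Z$ so that $n=|X|$ is even. This is possible: take $Z$ to consist of copies of $G/N$, and add one more if $n$ is odd.

Let $\ell$ be a prime dividing $\mu$. Replacing $m$ by $m+2$ adds $\mu$ to $n$. So for some large $m\ge\mu$, the largest power $q$ of $\ell$ dividing $n$ also divides $\mu$.

Let $Z_\ell$ be the set of $q$-element subsets of $X$, with the action induced by $\rho$. It is transitive by Step 2. By Lemma 1(b), any $q$-element set of ports of $X$ is a port of $Z_\ell$. So $Z_\ell$ is a piece. Its size $\binom nq$ is prime to $\ell$ by Lucas's theorem.

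For odd $\ell$, two copies of $Z_\ell$ have trivial sign and total size prime to $\ell$. For $\ell=2$, a transposition of $X$ induces $\binom{n-2}{q-1}$ transpositions of $Z_2$. This number is even, because $n$ and $q$ are even. So $Z_2$ has odd size and trivial sign. Hence $\mathcal A\supseteq\mathbb Z/\mu\times\{1\}$.

Let $G$ act on $\{\pm1\}$ through $\varepsilon$. Since $K\le\ker\varepsilon$, every orbit on $Z_2\times\{\pm1\}$ contains a port. This set has sign $\varepsilon$, which proves the claim.

The set $X_0$ is itself a piece. So for each residue $j$ modulo $\mu$ we can choose $Z$, containing the $k$ required pieces, such that $X_0\sqcup Z$ has type $(j,\varepsilon)$. As $m$ runs over the large odd integers, $|X|$ runs over all large integers congruent to $j$. By Lemma 1(a), the sign character of $\rho$ is $\varepsilon$. ∎

## 4. Ports from trees

A family $\Omega\subseteq G\omega$ of pairwise disjoint hyperplanes has a dual tree $T$. Its edges are the members of $\Omega$, and its vertices are the complementary regions.

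**Lemma 3.** *Let $\Lambda\trianglelefteq L$ be finite-index subgroups of $G$ with $\Lambda\le N$. Suppose that $L$ preserves $\Omega$ and acts on $T$ without inversions, and that $\Lambda$ contains the stabilizer in $N$ of each member of $\Omega$. Put $\Delta=\Lambda\backslash T$. Then (H2) holds provided that:*

(i) *$\dim H^1(\Delta;\mathbb Q)\ge3$, and no non-trivial element of $L/\Lambda$ acts on $H^1(\Delta;\mathbb Q)$ as a scalar;*

(ii) *every $d\in E$ with $[d,L]\le\Lambda$ lies in $L$.*

*Proof.* Choose a spanning tree of the finite graph $\Delta$. Represent the other edges by $h_1\omega,\dots,h_r\omega$, and put $P=\{h_i^{-1}\Lambda\}$.

Since $h_iKh_i^{-1}\le\Lambda$, the group $K$ fixes $P$ pointwise. Suppose $g\in D$ and $gh_i^{-1}\Lambda=h_j^{-1}\Lambda$. Then $\lambda=h_jgh_i^{-1}$ lies in $\Lambda$, and $\lambda h_i\omega$ meets $h_j\omega$. Hence $i=j$ and $g\in N\cap D=K$. So $P$ is a set of $r$ ports.

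The labelled edges of $\Sigma^{(1)}\times\{x_0\}$ are those dual to the hyperplanes in the orbits $\Lambda h_i\omega$. Thus $P$ is non-separating. Also $V_P=H^1(\Delta;\mathbb Q)$, pulled back along the surjection $\Lambda\to\pi_1\Delta$. In particular, $L$ preserves $V_P$.

If $d$ acts on $V_P$ as a scalar, then $[d,l]$ acts trivially on $V_P$ for all $l\in L$. We will only use the lemma when $L$ is normal in $E$, and we take this as part of its hypotheses. Then $[d,l]\in L$, so $[d,l]\in\Lambda$ by (i). Now (ii) gives $d\in L$, and (i) gives $d\in\Lambda$. ∎

Suppose that $T$ has no leaves and is not a line. Call $L$ *fine* if every vertex of $T$ meets two $L$-inequivalent edges and some vertex meets three. Then $L\backslash T$ has minimum degree at least 2 and more edges than vertices. Finite-index subgroups of fine groups are fine.

If $L$ is normal in a group acting on $T$ with finitely many orbits, then $L$ is fine as soon as a fixed finite set of edges is pairwise $L$-inequivalent.

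## 5. Making quasiconvex subgroups finite

In a group of class $\mathcal S$, quasiconvex subgroups are closed in the profinite topology [Ag, HW]. So are their double cosets [Mi]. The next lemma is assembled from published Dehn filling theorems. Bars denote images in a quotient.

**Lemma 4.** *Let $E\in\mathcal S$, let $E_1\trianglelefteq E$ have finite index, and let $\mathcal Q$ be a finite family of quasiconvex subgroups of infinite index. There is a normal subgroup $R\le E_1$ of $E$ such that $E/R\in\mathcal S$, every member of $\mathcal Q$ has finite image, and*
$$\overline{Q}_3\cap\overline{Q}_1\overline{Q}_2=\overline{Q_3\cap Q_1Q_2}\qquad(Q_1,Q_2,Q_3\in\mathcal Q).\tag{3}$$

*Proof.* The *height* $h$ of $\mathcal Q$ is the largest number of distinct cosets $gQ$ for which the conjugates $gQg^{-1}$ have infinite intersection. It is finite, and we induct on it. If $h=0$, take $R=1$.

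Let $h>0$. By separability, shrink $E_1$ so that $|E:E_1Q|>h$ for all $Q\in\mathcal Q$.

Let $\mathcal P$ be the induced peripheral structure. It consists of the commensurators of the minimal infinite intersections of conjugates of members of $\mathcal Q$, up to conjugacy. It is a finite, almost malnormal family of quasiconvex subgroups of infinite index. The members of $\mathcal Q$ are full relatively quasiconvex in $(E,\mathcal P)$ [AGM1; GM, §6].

Let $R$ be the normal closure of finite-index normal subgroups of the members of $\mathcal P$, each chosen inside a sufficiently small fixed finite-index subgroup. By residual finiteness, this gives a sufficiently long $\mathcal Q$-filling in the sense of [GM]. We may take $R\le E_1$. The following results then apply.

- $\bar E=E/R$ is hyperbolic, and the images of the members of $\mathcal Q$ form a quasiconvex family of height less than $h$ [AGM1; Ag, Appendix; GM, §6].
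- $\bar E$ is virtually compact special, by the malnormal special quotient theorem [Wi, AGM2].
- Fix subsets $S_i\subseteq Q_i$ such that $t_1t_2t_3\neq1$ whenever all $t_i\in Q_i\setminus S_i$. Then $t_1t_2t_3\notin R$ whenever all $t_i\in Q_i\setminus(R\cap Q_i)S_i$ [GM, Theorem 6.4, arXiv numbering].

The last statement, with $S_1=S_2=\emptyset$ and $S_3=(Q_3\cap Q_1Q_2)^{-1}$, gives (3).

Since $E$ has no non-trivial finite normal subgroup, $(E,\mathcal P)$ has a loxodromic element $g$ whose maximal elementary subgroup is $\langle g\rangle$. This subgroup can be added to $\mathcal P$ [AMO]. Apply the filling theorem [Os, Theorem 1.1], with trivial kernel for $\langle g\rangle$. For long fillings, $\bar E$ is non-abelian and contains $\langle g\rangle$ as an infinite almost malnormal subgroup.

Any element of $\bar E$ normalizing a non-trivial subgroup of $\langle g\rangle$ therefore lies in $\langle g\rangle$. So $\bar E$ is non-elementary and has no non-trivial finite normal subgroup. Thus $\bar E\in\mathcal S$.

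Each $\bar Q$ has index greater than $h$. A finite-index subgroup of an infinite group has height equal to its index, so $\bar Q$ has infinite index. Apply the induction hypothesis to $\bar E$. ∎

## 6. Proof of Theorem B

Let $E$ act properly and cocompactly on $\Sigma$. Choose $\omega$ so that $t\alpha\subsetneq\alpha$ for some $t\in E$. Any hyperplane crossed by the axis of an element of infinite order has this property [CS, §2].

The stabilizer $C$ of $\alpha$ in $G$ acts cocompactly on $\omega$. It is quasiconvex of infinite index, so the limit set of $\omega$ is nowhere dense. By cocompactness, $D$ and $D\setminus C$ are finite unions of double cosets of $C$. Both are therefore profinitely closed.

**Condition (H1).** Given $g\in G$, choose a loxodromic element of $G$ whose fixed points avoid the limit sets of $\omega$ and $g^{-1}\omega$. A high power $h$ of it satisfies $h\notin D$ and $gh\notin D$. Since $g=(gh)h^{-1}$, the group $G$ has a finite generating set $g_1,\dots,g_k$ outside $D$.

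Choose a finite-index subgroup $N_0\trianglelefteq E$ such that
$$N_0\le\ker\varepsilon,\qquad N_0\cap B=\emptyset,\qquad N_0\cap D\subseteq C,\qquad g_i\notin DN_0 .$$
These conditions pass to every smaller normal subgroup $N$.

**Condition (H2).** Let $\Omega=N_0\omega$, with dual tree $T$. A power of $t$ lies in $N_0$, so $T$ has no leaves.

If $T$ were a line, then $N_0\cap C$ would be a normal quasiconvex subgroup of infinite index in $N_0$, hence finite. Then $E$ would be virtually cyclic. So $T$ is not a line. By separability, $N_0$ contains a fine finite-index subgroup $N_1\trianglelefteq E$.

Apply Lemma 4 to $\mathcal Q=\{C\}$ with $R\le N_1$. The group $\bar E=E/R$ is virtually torsion-free. So we can choose a finite-index subgroup $L\trianglelefteq E$ with $R\le L\le N_1$ and $\bar L$ torsion-free. The stabilizer in $L$ of every edge of $T$ then lies in $R$.

The centralizer of $\bar L$ in $\bar E$ is a finite normal subgroup, so it is trivial. Hence each $d\in E\setminus L$ induces a non-inner automorphism of $\bar L$. We use two known facts:

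- an automorphism of a torsion-free non-elementary hyperbolic group that preserves all conjugacy classes is inner [MO];
- virtually compact special hyperbolic groups are conjugacy separable [MZ].

Apply these to representatives of the finitely many non-trivial cosets of $L$. We obtain a finite-index subgroup $N\trianglelefteq E$ with $R\le N\le L$ such that no $d\in E\setminus L$ centralizes $L/N$. We may assume $|L:N|\ge3$.

Take $\Lambda=N$. Then (ii) of Lemma 3 holds. The group $L/N$ acts freely on the edges of $\Delta=N\backslash T$. Let $e>v$ be the numbers of edges and vertices of $L\backslash T$.

As a representation of $L/N$, the cochain space $C^1(\Delta;\mathbb Q)$ consists of $e$ copies of the regular representation. The space $C^0(\Delta;\mathbb Q)$ is a summand of $v$ copies. Thus $H^1(\Delta;\mathbb Q)$ contains the regular representation, which gives (i).

Lemma 3 and Proposition 2 complete the proof. ∎

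## 7. Proof of Theorem A

Let $W=\langle s_i:i\in I\rangle$ be the Coxeter group of $M$, and let $W^+$ be its even subgroup. The hypotheses force $|I|\ge3$. Put $E=W\rtimes\operatorname{Aut}M$.

The group $E$ is non-elementary hyperbolic, and it acts properly and cocompactly on the Niblo–Reeves cube complex [NR]. We use three standard facts about an infinite irreducible Coxeter group:

- it has no non-trivial finite normal subgroup;
- its non-trivial diagram automorphisms are outer;
- its proper standard parabolic subgroups $W_J$ are convex and have infinite index.

The first two show that $E\in\mathcal S$.

**An infinite hypertope with finite residues.** For $J_1,J_2,J_3\subseteq I$ we have
$$W_{J_3}\cap W_{J_1}W_{J_2}=W_{J_3\cap J_1}W_{J_3\cap J_2}.\tag{4}$$
Indeed, by the deletion condition, an element of $W_{J_1}W_{J_2}$ has a reduced expression consisting of a $J_1$-word followed by a $J_2$-word. If the element lies in $W_{J_3}$, then all these letters lie in $J_3$.

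Apply Lemma 4 to the proper subgroups $W_J$, with $E_1\le W^+$ torsion-free. We obtain $\bar E=\bar W\rtimes\operatorname{Aut}M\in\mathcal S$, in which every proper $\bar W_J$ is finite. The rank two parabolic subgroups embed in $\bar W$. By (3), identity (4) holds in $\bar W$; it is trivial if some $J_i=I$.

By [BC, Theorems 3.6.9 and 3.4.6], this identity says that $\bar W$, with $i$-adjacency given by right multiplication by $s_i$, is the chamber system of a residually connected geometry $\widehat\Gamma$. So $\widehat\Gamma$ is a regular hypertope with diagram $M$. Its incidence graph is locally finite, and $\bar E$ acts on it with finite stabilizers.

**Finite quotients.** Choose $G$ and $\varepsilon$ as follows.

| Case | $G$ | $\varepsilon$ |
|---|---|---|
| regular, $F=A_n$ | $\bar W\rtimes H$ | trivial |
| regular, $F=S_n$ | $\bar W\rtimes H$ | $s_i\mapsto-1$, $H\to1$ |
| chiral, $F=A_n$ | $\bar W^+\rtimes H$ | trivial |

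Choose representatives of the finitely many $G$-orbits of elements of $\widehat\Gamma$. Let $B$ be the finite set of non-trivial elements of $G$ that move some representative a distance at most 3 in the incidence graph.

Let $\rho$ be given by Theorem B with $E_0=\bar W^+$, and put $U=\bar W\cap\ker\rho$. The normalizer of $U$ contains $G$ and normalizes $E_0\cap\ker\rho$. Hence it equals $G$.

Let $\Gamma=U\backslash\widehat\Gamma$, where two orbits are incident if they have incident representatives. Every non-trivial element of $U$ moves every element of $\widehat\Gamma$ a distance at least 4. So the quotient map takes the residue of each element isomorphically onto the residue of its image. Also $\Gamma$ is connected. Therefore $\Gamma$ is a finite hypertope with diagram $M$, and its chambers are the cosets $Uw$.

**Correlations.** A correlation of $\Gamma$ induces some $\tau\in\operatorname{Aut}M$ on the types. If it sends the chamber $U$ to $Uu$, then it sends $Uw$ to $Uu\,\tau(w)$ for all $w$. This formula is well defined only if $u\tau$ normalizes $U$. Conversely, every element normalizing $U$ induces a correlation. Hence
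$$\operatorname{Cor}\Gamma=G/U,\qquad \operatorname{Aut}\Gamma=(G\cap\bar W)/U.$$

The group induced on the types is exactly $H$, and $\Gamma$ is regular or chiral as stated. For large $n$ we have $\rho(G\cap\bar W)=\rho(G)=F$, so $\operatorname{Aut}\Gamma\cong F$. The natural map $G/U\to F\times H$ is injective, and the two groups have the same order. ∎

## 8. Proof of Theorem C

Let $W$ be the Coxeter group. Take $E=G$ and $\varepsilon=1$.

Let $V$ be the geometric representation of $W$ modulo the radical of its form. Scale the form so that roots satisfy $(\beta,\beta)=2$. Then $r=\dim V\ge3$. The action on $V$ is faithful, by a theorem of Vinberg (see [Co]). Its Zariski closure contains $\mathrm{SO}(V)$ [BH], and so does the closure of every finite-index subgroup.

Let $\Sigma$ be the Niblo–Reeves complex [NR]. Its half-spaces correspond to roots, and two hyperplanes cross only if their reflections generate a finite group. Finite subgroups of $W$ have bounded order. So there is a finite set $\mathcal C=-\mathcal C$ with the following property: if the hyperplanes of $\beta$ and $\beta'$ meet, then $(\beta,\beta')\in\mathcal C$, and this value is $\pm2$ exactly when they coincide.

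**Generic roots.** Fix a root $\alpha$. For $v\ne0$, the function $h\mapsto(v,h\alpha)$ is non-constant on the irreducible variety $\mathrm{SO}(V)$. So for each $g\in G$ there is $h\in G$ with $(\alpha,h\alpha)\notin\mathcal C$ and $(\alpha,gh\alpha)\notin\mathcal C$. Thus $G$ has generators $g_1,\dots,g_k$ with $(\alpha,g_i\alpha)\notin\mathcal C$.

In the same way, choose successively roots $\beta_1,\dots,\beta_r\in G\alpha$ that form a basis of $V$ and satisfy $(\beta_i,\beta_j)\notin\mathcal C$ for $i\ne j$. Let $\omega_i$ be their hyperplanes.

**Congruence subgroups.** The roots span a lattice over the ring of integers of a number field. Choose a prime $\mathfrak p$ of odd residue characteristic such that:

- the $\beta_i$ form a basis of this lattice localized at $\mathfrak p$;
- distinct numbers among $\mathcal C$, the $(\beta_i,\beta_j)$ and the $(\alpha,g_i\alpha)$ remain distinct modulo $\mathfrak p$.

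Let $G_j$ and $G_j^\pm$ consist of the elements of $G$ congruent modulo $\mathfrak p^j$ to $1$ and to $\pm1$ respectively. Reducing inner products modulo $\mathfrak p$ shows that:

- $g_i\notin DG_1^\pm$;
- $G_1^\pm\cap D$ stabilizes $\omega$;
- the hyperplanes in $\Omega=\bigcup_iG_1^\pm\omega_i$ are pairwise disjoint.

There are two cases.

*Case I.* For all large $j$, no element of $G_j^\pm$ sends $\alpha$ to $-\alpha$. Put $N_j=G_j^\pm$.

*Case II.* Every $G_j^\pm$ contains an element sending $\alpha$ to $-\alpha$. Put $N_j=G_j$.

In both cases, for large $j$, the group $N_j\cap D$ preserves $\alpha$ and (H1) holds for $N_j$. The quotients $N_j/N_{j'}$ have odd order. Also $N_j\cap B=\emptyset$ for large $j$, since $W$ has trivial centre.

**The tree.** Let $T$ be dual to $\Omega$. The orbit of $\omega_i$ under the normal core of $G_1$ in $W$ is infinite. It is invariant under the reflection in $\omega_i$, so it has members on both sides of $\omega_i$. Hence $T$ has no leaves.

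The group $G_1$ acts faithfully on $T$, since the $\beta_i$ form a basis. It is not virtually cyclic, so $T$ is not a line.

By faithfulness on $V$, distinct hyperplanes have roots that are distinct up to sign in $V$. They are therefore $N_j$-inequivalent for large $j$. Fix a large $j$ such that $L=N_j$ is fine.

Choose a non-separating edge of $L\backslash T$, represented by $\eta\in\Omega$. Counting signed crossings of this edge defines a surjection $\theta:L\to\mathbb Z$ that vanishes on edge stabilizers.

By Burnside's theorem, $L$ spans $\operatorname{End}(V)$. So for large $j'>j$, any element of $G$ commuting with $L$ modulo $\mathfrak p^{j'}$ is scalar modulo $\mathfrak p^j$. It preserves the form, so it lies in $G_j^\pm$. Fix such a $j'$ and put
$$N=N_{j'},\qquad \Lambda=N\cap\theta^{-1}(3\mathbb Z).$$
Then $L\trianglelefteq G$, $\Lambda\trianglelefteq L$, and $\Lambda$ contains the edge stabilizers of $N$. We check the two conditions of Lemma 3.

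**Condition (i).** The graph $L\backslash T$ has first Betti number at least 2. Its threefold cover defined by $\theta$ has first Betti number at least 4, and hence so does $\Delta=\Lambda\backslash T$.

Suppose $l\in L$ fixes every edge of $\Delta$. Then $l\beta_i\in\Lambda\beta_i$ for each $i$. So $3\mid\theta(l)$ and $l\beta_i\equiv\pm\beta_i\pmod{\mathfrak p^{j'}}$. All the signs agree with the scalar $l\bmod\mathfrak p$. Thus $l\in\Lambda$, and $L/\Lambda$ acts faithfully on $\Delta$.

The automorphism group of a finite connected graph with no leaves and first Betti number at least 2 acts faithfully on its first cohomology (see [Zi]). As $L/\Lambda$ has odd order, none of its elements acts as $-1$. This proves (i).

**Condition (ii).** Suppose $[d,L]\le\Lambda$. Each commutator $[d,l]$ is congruent to $\pm1$ modulo $\mathfrak p^{j'}$ and to $1$ modulo $\mathfrak p$. It is therefore congruent to $1$ modulo $\mathfrak p^{j'}$, and so $d\in G_j^\pm$. In Case I this says that $d\in L$.

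In Case II, suppose $d\notin L$. Since $G_j^\pm$ is normal in $G$, it contains an element that exchanges the two sides of $\eta$. That element lies in $Ld$. Hence $\theta(dld^{-1})=-\theta(l)$ for all $l\in L$. If $\theta(l)=1$, then $\theta(dld^{-1}l^{-1})=-2$, contradicting $[d,L]\le\Lambda$. This proves (ii).

Proposition 2 now gives the first statement of Theorem C. For the second, a Coxeter group that is not virtually abelian maps onto an irreducible factor that is neither spherical nor affine. Conversely, a virtually abelian group has only finitely many alternating quotients. ∎
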